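\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\G}{\mathbb G}
\newcommand{\B}{\mathbb B}
\newcommand{\R}{\mathbb R}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\mm}{\mathbf m}
\newcommand{\one}{\mathbf 1}
\newcommand{\ep}{\varepsilon}
\newcommand{\sm}{\setminus}
\newcommand{\der}{\partial}
\newcommand{\lan}{\langle}
\newcommand{\ran}{\rangle}
\newcommand{\res}{\mathbin{\llcorner}}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\spt}{spt}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Plateau's problem and shape of the unit ball]{Plateau's problem in stratified groups and shape of the unit ball}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve Plateau's problem for closed sets of codimension one in noncommutative nilpotent groups. In every two step stratified group whose metric unit ball is convex, each boundary spanned by a set of finite spherical measure is spanned by one of least measure. In Heisenberg groups with the sub-Riemannian or the Cygan-Kor\'anyi distance, the same holds for the Hausdorff measure. Solutions are Ahlfors regular and intrinsically rectifiable, and outside a closed negligible set they locally bound perimeter minimizers. In contrast with normed spaces, the shape of the ball matters. In every noncommutative stratified group, Busemann's theorem on the minimality of hyperplanes fails for some homogeneous distance, and already in step two Plateau's problem may have no solution.
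\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A theory of area is ultimately tested on Plateau's problem. Since Reifenberg's work \cite{Rei}, its formulation for soap films asks for a closed set of least Hausdorff measure among those spanning a given boundary. No orientation, multiplicity or topological type is prescribed, and singular junctions are allowed. In Euclidean space this problem is well understood, see for instance \cite{HP}, \cite{DGM} and \cite{DDG}.

In stratified groups, existence is known for sets of least perimeter \cite{GN} and for graphs \cite{Pau}, \cite{CHY}. We are not aware of any existence theorem for the Hausdorff measure of spanning sets of codimension one, even in the first Heisenberg group. Here hypersurfaces need not have Lipschitz parametrizations, and the usual projection and monotonicity arguments are not available. Moreover, the measure depends on the choice of a homogeneous distance.

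Magnani's area formula \cite{Mag17} describes this dependence. Let $\G=V_1\oplus\cdots\oplus V_\iota$ have topological dimension $n\ge2$, Hausdorff dimension $Q$ and a homogeneous distance $d$. For $\nu\in V_1\sm\{0\}$, let $N(\nu)$ be the vertical hyperplane orthogonal to $\nu$. Throughout, $\cM$ is either the spherical measure $\cS_0^{Q-1}$ or the Hausdorff measure $\cH_0^{Q-1}$, built from the gauge $(\diam A/2)^{Q-1}$. By \emph{test sets} we mean closed balls in the first case and compact sets in the second. With $\cH^{n-1}$ the Euclidean area, we define the \emph{area integrand} by $\Phi(0)=0$ and
\begin{equation}\label{eq:Phi}
\Phi(\nu)=\frac{|\nu|}{\sup\{\cH^{n-1}(A\cap N(\nu)):\ A\text{ test set},\ \diam A\le2\}}\,.
\end{equation}
For the spherical measure, the denominator is the factor $\beta(d,\nu)$ of \cite{Mag17}. We show that Plateau's problem is governed by the convexity of $\Phi$.

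Fix a compact set $\Gamma\subset\G$ and put $\Omega=\G\sm\Gamma$. Let $\cC$ be a nonempty family of noncontractible loops of $\Omega$, closed under free homotopy. Following \cite{HP} and \cite{DGM}, a relatively closed set $K\subset\Omega$ is \emph{spanning} if it meets every loop of $\cC$.

We say that $\G$ has the \emph{De Giorgi property} if every set of finite perimeter has $\G$-rectifiable reduced boundary and blows up to a vertical halfspace at almost every point of it. This holds in all two step groups \cite{FSSC} and in the groups of higher step considered in \cite{Mar} and \cite{LM}. The general case is the subject of the recent preprint \cite{BR}, on which nothing here depends.

\begin{The}[Solution of Plateau's problem]\label{the:main}
Let $\G$ have the De Giorgi property and let $\Phi$ be convex. If some spanning set has finite measure, then there is a spanning set $K$ of least measure $\cM$. It is $\G$-rectifiable, $K\cup\Gamma$ is compact and
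\[
c\,r^{Q-1}\le\cM(K\cap\B(x,r))\le C\,r^{Q-1}\qquad\text{for }x\in K,\quad 0<r<c\,d(x,\Gamma).
\]
Every minimizing sequence $K_j$ has a subsequence for which $\cM\res K_j$ converges weakly$^*$ in $\Omega$ to $\cM\res K$, for one such minimizer $K$.

The integrand $\Phi$ is convex in each of the following cases:
\begin{enumerate}
\item $\cM$ is the spherical measure and the unit ball $\B(0,1)$ is convex;
\item $\cM$ is the spherical measure and $d$ is $V_1$-vertically symmetric in the sense of \cite{Mag17};
\item $\cM$ is either measure, and a group of graded automorphisms preserving $d$ acts on $V_1$ orthogonally, and transitively on the unit sphere.
\end{enumerate}
\end{The}

Case (3) includes the sub-Riemannian, Cygan-Kor\'anyi and $d_\infty$ distances of all Heisenberg groups.

The core of the proof works in any step. Call a Borel set \emph{admissible} if its intersection with the reduced boundary of any set of finite perimeter is $\G$-rectifiable. All $\G$-rectifiable Borel sets are admissible, and so are all piecewise smooth hypersurfaces. Under the De Giorgi property every Borel set is admissible. We set
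\[
\mm=\inf\{\cM(K): K\text{ is spanning and admissible}\}.
\]

\begin{The}[Groups of arbitrary step]\label{the:all}
Let $\G$ be any stratified group. If $\Phi$ is convex and $\mm<\infty$, then there is a spanning set $K$ with $\cM(K)\le\mm$.
\end{The}

Without the De Giorgi property we do not claim that this set is admissible, or that it minimizes among all closed sets.

The next result reduces the almost everywhere regularity of soap films to that of perimeter minimizers. We write $P_\Phi(E,\cdot)=\Phi(\nu_E)|\der_HE|$. In cases (2) and (3), this is a constant multiple of the usual perimeter measure.

\begin{The}[Local structure of minimizers]\label{the:two}
Let $K$ be a minimizer given by Theorem~\ref{the:main}. Outside a relatively closed $\cM$-negligible set, each point of $K$ has an open neighborhood $U$ such that $K\cap U=\der W\cap U$, where $W$ is open and minimizes $P_\Phi(\cdot,U)$ under compactly supported perturbations. In $U$ we have $\cM\res K=P_\Phi(W,\cdot)$.
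\end{The}

In a normed space, $\Phi$ is always convex by Busemann's theorem \cite{Bus}. This turns out to characterize commutative groups.

\begin{The}[Failure of Busemann's theorem]\label{the:fail}
Let $\G$ be noncommutative and let $\cM$ be either measure. There are a homogeneous distance and a Euclidean disc $D$ in a vertical hyperplane such that $\Phi$ is not convex and $D$ does not minimize $\cM$ among the sets spanning its boundary.

If $\dim V_1\ge3$, they can be chosen so that no admissible spanning set has measure $\mm$. In a two step group, Plateau's problem for this smooth sphere then has no solution.
\end{The}

We will also see that the convexity of $\Phi$ is necessary for the conclusion of Theorem~\ref{the:main}. We do not know whether nonexistence can occur when $\dim V_1=2$.

Our scheme for existence comes from the Euclidean works \cite{DGM} and \cite{DDG}. From them we take the idea of passing to the limit in the measures, the cup competitors, and the use of the components of the complement. The sharp lower bound on the limit measure is obtained through the Federer density of \cite{Mag15} and \cite{Mag17}. Since this density is an upper limit, one flat blow-up is enough to bound it from below, and \cite{AKL} provides such a blow-up in every stratified group.

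\section{Notation and known results}

We identify $\G$ with its Lie algebra, so that $x^{-1}=-x$, and fix a scalar product for which the layers are orthogonal. Dilations are denoted by $\delta_r$, closed $d$-balls by $\B(x,r)$, and the Lebesgue measure of $A$ by $|A|$. Vectors of $V_1$ also denote left invariant vector fields. Positive constants $c,C$ depend only on these data. The function $\Phi$ is even and one-homogeneous, and $c|\nu|\le\Phi(\nu)\le C|\nu|$.

We write $U(x,r)$, or just $U_r$, for open balls of the sub-Riemannian distance, which is bi-Lipschitz equivalent to $d$. These balls are contractible, by dilations. For $a<b$, mollifying a function of the distance gives a cutoff
\begin{equation}\label{eq:cut}
\eta\in C_c^\infty(U_b;[0,1]),\qquad \eta=1\text{ on }U_a,\qquad|\nabla_H\eta|\le 2/(b-a).
\end{equation}

If $E$ has locally finite perimeter, then $D_H\one_E=\nu_E|\der_HE|$, and $|\der_HE|$ is concentrated on the reduced boundary $\cF_HE$, see \cite{Amb}. A set is $\G$-rectifiable if, up to an $\cM$-negligible set, it is covered by countably many $\G$-regular hypersurfaces. From \cite{GN} we use the compactness theorem and the coarea formula for $BV$ functions, and the relative isoperimetric inequality
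\begin{equation}\label{eq:iso}
\min\{|U_r\cap E|,|U_r\sm E|\}\le C\,|\der_HE|(U_r)^{p},\qquad p=\frac Q{Q-1}\,.
\end{equation}

\begin{The}[Area formula]\label{the:area}
If $E\subset\G$ has finite perimeter and $\cF_HE$ is $\G$-rectifiable, then $\cM\res\cF_HE=P_\Phi(E,\cdot)$.
\end{The}

For the spherical measure this is \cite[Theorem~1.2]{Mag17}. For the Hausdorff measure, note first that both measures satisfy
\begin{equation}\label{eq:flat}
\cM\res N(\nu)=\Phi(\nu)\,\cH^{n-1}\res N(\nu)\qquad\text{for }|\nu|=1.
\end{equation}
One inequality follows from \eqref{eq:Phi}. The other follows by taking Vitali coverings by copies of an almost optimal test set, as in \cite{Rig}. By the area formula of \cite{JNV}, the density of $\cH_0^{Q-1}$ with respect to $\cS_0^{Q-1}$ on a $\G$-regular hypersurface is almost everywhere the same as on its tangent hyperplane. This gives the Hausdorff case. Formula \eqref{eq:flat} also holds on parallel hyperplanes, since left translations map one onto another with Jacobian one.

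The characteristic set of a smooth hypersurface is $\cM$-negligible \cite{Mag06}. Smooth hypersurfaces are therefore $\G$-rectifiable, and on them $\cM$ is locally bounded by a multiple of $\cH^{n-1}$. Together with Sard's theorem and the coarea formula, this gives
\begin{equation}\label{eq:coarea}
\int_\R\cM(\{u=t\}\cap A)\,dt=\int_A\Phi(\nabla_Hu)\,dx
\end{equation}
for every smooth function $u$ and every Borel set $A$.

\begin{The}[{\cite[Theorem~1.2]{AKL}}]\label{the:AKL}
Let $E$ have locally finite perimeter in a stratified group. For $|\der_HE|$-almost every $x$ there are radii $r_k\to0$ such that $\delta_{1/r_k}(x^{-1}E)$ converges in $L^1_{\rm loc}$ to $\{y:\lan y,\nu_E(x)\ran>0\}$.
\end{The}

The \emph{Federer density} of a Radon measure $\mu$ on $\Omega$ is
\[
\theta(\mu,x)=\inf_{\ep>0}\ \sup\Big\{\frac{\mu(A)}{(\diam A/2)^{Q-1}}:\ A\text{ test set},\ x\in A,\ 0<\diam A<\ep\Big\}.
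\]
By Vitali's covering theorem, see \cite[2.10.18]{Fed}, every Borel set $R\subset\Omega$ satisfies
\begin{equation}\label{eq:Fed}
\theta(\mu,\cdot)\ge t>0\ \text{ on }R\quad\Longrightarrow\quad t\,\cM\res R\le\mu\,.
\end{equation}

\section{Components of the complement and competitors}

\begin{Lem}\label{lem:comp}
Let $O$ be open and let $K\subset O$ be relatively closed and admissible, with $\cM(K)<\infty$. If $E$ is a union of components of $O\sm K$, then $E$ has finite perimeter in $O$, and there
\[
P_\Phi(E,\cdot)=\cM\res\cF_HE\le\cM\res K.
\]
\end{Lem}

\begin{proof}
Fix $O'\Subset O$ and $\ep>0$. Cover $K\cap\overline{O'}$ by finitely many balls $U(x_i,r_i)$ with $r_i<\ep$ and $\sum r_i^{Q-1}\le C\cM(K)+\ep$. Let $\eta_i$ be the cutoffs between the radii $r_i$ and $2r_i$. The function $u=\one_E\min_i(1-\eta_i)$ is locally Lipschitz in $O'$, and
\[
\int_{O'}|\nabla_Hu|\le C\sum r_i^{Q-1},\qquad\int_{O'}|u-\one_E|\le C\ep\sum r_i^{Q-1}.
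\]
Hence $E$ has finite perimeter in $O$. If $V\Subset O$ is a smooth open set, then $E\cap V$ has finite perimeter in $\G$. Its reduced boundary lies in $K\cup\der V$, so it is $\G$-rectifiable. Theorem~\ref{the:area} now gives the claim in $V$.
\end{proof}

Let $K$ be as in the lemma, with $U(x,r)\subset O$. Observe that $|K|=0$. We define
\[
v(K,x,r)=|U(x,r)\sm W|,
\]
where $W$ is a component of $U(x,r)\sm K$ of largest volume. There is a union $E$ of components of $U_r\sm K$ such that
\begin{equation}\label{eq:split}
\min\{|E|,|U_r\sm E|\}\ge v(K,x,r)/3.
\end{equation}
Indeed, if $|W|\ge|U_r|/3$ we take $E=W$. Otherwise we add components one at a time, until the total volume lies between $|U_r|/3$ and $2|U_r|/3$. By \eqref{eq:iso} and Lemma~\ref{lem:comp},
\begin{equation}\label{eq:v}
v(K,x,r)\le C\,\cM(K\cap U(x,r))^p.
\end{equation}

The following lemma takes the place of Lipschitz deformations.

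\begin{Lem}[Replacement]\label{lem:rep}
Let $K$ be spanning, let $U_r\subset\Omega$, let $V\Subset U_r$ be open and let $L\subset\overline V$ be compact. Assume that any two points of $\der V$ joined by a path in $\overline V\sm L$ belong to the same component of $U_r\sm K$. Then $(K\sm V)\cup L$ is spanning.
\end{Lem}

\begin{proof}
Suppose that $\gamma\in\cC$ avoids this relatively closed set. Since $\gamma$ is not contractible, it is not contained in $V$. Thus $\gamma^{-1}(V)$ is a union of disjoint open arcs, whose endpoints are mapped to $\der V$. Finitely many of them cover the compact set $\gamma^{-1}(K)$. On each of these arcs, replace $\gamma$ by a path in $U_r\sm K$ with the same endpoints. As $U_r$ is simply connected, the new loop belongs to $\cC$. It avoids $K$, a contradiction.
\end{proof}

\begin{Lem}\label{lem:cup}
Let $K$ be spanning and admissible, with $\cM(K)\le\mm+\ep<\infty$. If $U(x,b)\subset\Omega$ and $0<a<b$, then
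\begin{equation}\label{eq:cup}
\cM(K\cap U(x,a))\le\frac{C}{b-a}\,v(K,x,b)+\ep.
\end{equation}
\end{Lem}

\begin{proof}
Let $W$ be a largest component of $U_b\sm K$ and take $\eta$ as in \eqref{eq:cut}. For a regular value $t\in(0,1)$, apply Lemma~\ref{lem:rep} with $V=\{\eta>t\}$ and $L=\{\eta=t\}\sm W$. The competitor is admissible, so
\[
\cM(K\cap U_a)\le\cM(\{\eta=t\}\sm W)+\ep.
\]
Integrate in $t$ and use \eqref{eq:coarea}.
\end{proof}

\section{Federer density of the limit measure}

\begin{proof}[Proof of Theorem~\ref{the:all}]
Let $K_j$ be admissible spanning sets with $\cM(K_j)\to\mm$. Up to a subsequence, $\mu_j=\cM\res K_j$ converges weakly$^*$ to a Radon measure $\mu$ on $\Omega$, with $\mu(\Omega)\le\mm$. We put $K=\spt\mu$.

\smallskip
\emph{Step 1: $K$ is spanning.} Suppose that $\gamma\in\cC$ avoids $K$. Choose $r>0$ so that all balls of radius $r$ centered on $\gamma$ are compactly contained in $\Omega\sm K$. Choose cyclically ordered points $x_1,\dots,x_k$ on $\gamma$, so that the arc from $x_{i-1}$ to $x_{i+1}$ lies in $U(x_i,r/2)$. Let $W_{ij}$ be a largest component of $U(x_i,r)\sm K_j$.

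We have $\mu_j(U(x_i,r))\to0$, so $|U(x_i,r)\sm W_{ij}|\to0$ by \eqref{eq:v}. For large $j$ we can therefore pick
\[
y_i\in U(x_i,r/2)\cap W_{i-1,j}\cap W_{ij}.
\]
Joining $y_i$ to $y_{i+1}$ inside $W_{ij}$, we obtain a loop that avoids $K_j$. Join also $x_i$ to $y_i$ inside $U(x_i,r/2)$. Each of the resulting quadrilaterals lies in a simply connected ball $U(x_i,r)$. The new loop is thus homotopic to $\gamma$, which is impossible because $K_j$ is spanning.

\smallskip
\emph{Step 2: density bounds.} Let $x\in K$ and $U(x,2r)\subset\Omega$. Put $f(a)=\mu(U(x,a))$. For $a<b\le r$, apply \eqref{eq:cup} and \eqref{eq:v} with the radii $a$ and $(a+b)/2$. Letting $j\to\infty$, we get
\[
f(a)\le\frac{C}{b-a}\,f(b)^p.
\]
The numbers $z_k=r^{1-Q}f\big((1+2^{-k})r/2\big)$ then satisfy $z_{k+1}\le C2^kz_k^p$. If $z_0$ is smaller than a suitable constant, induction gives $z_k\le 2^{-k/(p-1)}z_0$. This would imply $f(r/2)=0$, whereas $x\in\spt\mu$. An upper bound for $f(r)$ follows directly from \eqref{eq:cup}. Hence
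\begin{equation}\label{eq:dens}
c\,r^{Q-1}\le\mu(U(x,r))\le C\,r^{Q-1}.
\end{equation}
Since $\mu$ is finite, $K$ is bounded. By \eqref{eq:Fed}, we also have $\cM\res K\le C\mu$.

\smallskip
\emph{Step 3: sets of finite perimeter at every scale.} For the same $x$ and $r$, estimates \eqref{eq:cup} and \eqref{eq:dens} give $v(K_j,x,r)\ge cr^Q$ for large $j$. Choose $E_j$ as in \eqref{eq:split}. By Lemma~\ref{lem:comp}, a subsequence converges in $L^1(U_r)$ to a set $E$ of finite perimeter in $U_r$. Both $|E|$ and $|U_r\sm E|$ are at least $cr^Q$, so
\begin{equation}\label{eq:big}
|\der_HE|(U_r)\ge c\,r^{Q-1}.
\end{equation}
If $Y\in V_1$ and $\lan Y,\cdot\ran\le\Phi$, then Lemma~\ref{lem:comp} gives $Y\one_{E_j}\le\mu_j$. In the limit,
\begin{equation}\label{eq:cal}
Y\one_E\le\mu\qquad\text{in }U_r.
\end{equation}
All sufficiently short vectors $Y$ are allowed, so $|\der_HE|\le C\mu$.

\smallskip
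\emph{Step 4: the sharp bound.} Theorem~\ref{the:AKL} is local. Let $R_E\subset K\cap U_r$ be a Borel set of full $|\der_HE|$-measure on which its conclusion holds. We claim that $\theta(\mu,y)\ge1$ for every $y\in R_E$.

Put $\nu=\nu_E(y)$ and let $r_k$ be the corresponding radii. Since $\Phi$ is convex, there is $Y\in V_1$ with $\lan Y,\cdot\ran\le\Phi$ and $\lan Y,\nu\ran=\Phi(\nu)$. Given $\ep\in(0,1)$, choose a test set $A$ with
\[
\diam A\le2,\qquad\Phi(\nu)\,\cH^{n-1}(A\cap N(\nu))\ge1-\ep.
\]
After a left translation by an element of $N(\nu)$, we may assume that $0\in A$. Take a test set $A'$ of diameter at most $2+2\ep$ whose interior contains $A$, and a smooth function $\zeta$ with $\one_A\le\zeta\le\one_{A'}$. Set $E^k=\delta_{1/r_k}(y^{-1}E)$. By \eqref{eq:cal},
\[
\frac{\mu(y\,\delta_{r_k}A')}{r_k^{Q-1}}\ge-\int_{E^k}Y\zeta\,dx\ \longrightarrow\ \lan Y,\nu\ran\int_{N(\nu)}\zeta\,d\cH^{n-1}\ge1-\ep.
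\]
Thus $\theta(\mu,y)\ge(1-\ep)(1+\ep)^{1-Q}$, and the claim follows.

\smallskip
\emph{Step 5: conclusion.} Perform Step 3 for all $x$ in a countable dense subset of $K$ and all allowed rational $r$. Let $R$ be the union of the sets $R_E$ so obtained. By \eqref{eq:big}, the bound $|\der_HE|\le C\mu$ and \eqref{eq:dens},
\[
\mu(R\cap U(x,r))\ge c\,\mu(U(x,r))
\]
for every $x\in K$ and all small $r$. The measure $\mu$ is locally doubling, so Lebesgue's density theorem gives $\mu(K\sm R)=0$. By Step 2, also $\cM(K\sm R)=0$. Step 4 and \eqref{eq:Fed} now yield
\begin{equation}\label{eq:lsc}
\cM\res K=\cM\res R\le\mu.
\end{equation}
In particular, $\cM(K)\le\mm$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:main}]
All closed sets are now admissible. Hence $\mm\le\cM(K)\le\mu(\Omega)\le\mm$, and \eqref{eq:lsc} is an equality. The density estimates follow from \eqref{eq:dens}. The set $K$ is $\G$-rectifiable, because almost all of it lies in countably many reduced boundaries.

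It remains to check convexity in the three cases. In case (1), \cite[Theorem~5.2]{Mag17} gives
\[
\Phi(\nu)=\frac{|\nu|}{\cH^{n-1}(\B(0,1)\cap N(\nu))}\,.
\]
Busemann's theorem \cite{Bus} states that $\xi\mapsto|\xi|/\cH^{n-1}(B\cap\xi^\perp)$ is a norm for every origin symmetric convex body $B\subset\R^n$. So $\Phi$ is the restriction of a norm to $V_1$. In case (2), $\Phi$ is constant on the unit sphere by \cite[Theorem~6.1]{Mag17}. In case (3), the automorphisms preserve Lebesgue measure, because they preserve $\B(0,1)$. Being orthogonal on $V_1$, they also preserve $\cH^{n-1}$ between vertical hyperplanes. Again $\Phi$ is constant on the unit sphere.
\end{proof}

\section{Local structure of minimizers}

In this section $K$ is a minimizer given by Theorem~\ref{the:main} and $\mu=\cM\res K$. We first compare $K$ with boundaries of sets of finite perimeter.

\begin{Lem}\label{lem:two}
Let $W^+$ and $W^-$ be distinct components of $U_r\sm K$, where $U_r\subset\Omega$. Let $F$ have finite perimeter in $U_r$ and set $Z=(W^+\cap F)\cup(W^-\sm F)$. For $0<a<b<r$,
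\[
\mu(U_a)\le P_\Phi(F,\overline{U_b})+\frac C{b-a}\,|(U_b\sm U_a)\sm Z|.
\]
\end{Lem}

\begin{proof}
Let $u_k(y)=\int\psi_k(z)\one_F(z^{-1}y)\,dz$, where $\psi_k$ are standard mollifiers. This convolution commutes with $\nabla_H$, so Jensen's inequality gives
\[
\limsup_{k\to\infty}\int_{U_b}\Phi(\nabla_Hu_k)\,dx\le P_\Phi(F,\overline{U_b}).
\]
Fix $\ep\in(0,1/2)$. By \eqref{eq:coarea} there are regular values $t_k\in(\ep,1-\ep)$ with
\[
\limsup_{k\to\infty}\cM(\{u_k=t_k\}\cap U_b)\le(1-2\ep)^{-1}P_\Phi(F,\overline{U_b}).
\]
The open sets $Z_k=(W^+\cap\{u_k>t_k\})\cup(W^-\cap\{u_k<t_k\})$ converge to $Z$ in $L^1(U_b)$. Take $V=\{\eta>t\}$ as in Lemma~\ref{lem:cup} and
\[
L=(\{u_k=t_k\}\cap\overline V)\cup(\der V\sm Z_k).
\]
Along a path in $\overline V\sm L$ the sign of $u_k-t_k$ is constant. If its endpoints lie on $\der V$, they are therefore both in $W^+$ or both in $W^-$. Lemma~\ref{lem:rep} and minimality give $\mu(U_a)\le\cM(L)$. Integrate in $t$ using \eqref{eq:coarea}, then let $k\to\infty$ and $\ep\to0$.
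\end{proof}

\begin{proof}[Proof of Theorem~\ref{the:two}]
The points with the stated property form a relatively open subset of $K$. It suffices to show that $\mu$-almost every point has it.

Apply the proof of Theorem~\ref{the:all} to the constant sequence $K$. It shows that almost every $x\in K$ lies in $\cF_HE$, where $E$ belongs to a countable family of unions of components of the complement of $K$ in a ball. We may assume that $E$ blows up to a halfspace at $x$, that $x$ is a $\mu$-density point of $\cF_HE$, and that it is a Lebesgue point of $\nu_E$. Put $\nu=\nu_E(x)$.

By Lemma~\ref{lem:comp}, the total variation of $\mu-\Phi(\nu)\lan\nu,D_H\one_E\ran$ in $U(x,r)$ is $o(r^{Q-1})$. Hence the rescalings of $\mu$ tend to zero locally away from $N(\nu)$. By \eqref{eq:dens}, every compact set disjoint from $N(\nu)$ avoids $\delta_{1/r}(x^{-1}K)$ for small $r$.

The two halves of $U(0,1)\sm N(\nu)$ are connected, since a path in a halfspace can be shrunk into the ball by a dilation. Exhaust them by compact connected sets. Given $\ep>0$, for small $r$ we find distinct components $W^+\subset E$ and $W^-\subset\G\sm E$ of $U_r\sm K$ such that
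\[
|T|\le\ep r^Q,\qquad T=U_r\sm(K\cup W^+\cup W^-).
\]

We remove $T$ by an infiltration argument, in the spirit of \cite{Leo}. A set has density $1/2$ at almost every point of its reduced boundary. So $\mu$-almost no point belongs to all three reduced boundaries of $W^+$, $W^-$ and $T$. By Lemma~\ref{lem:comp},
\begin{equation}\label{eq:three}
P_\Phi(W^+,\cdot)+P_\Phi(W^-,\cdot)+P_\Phi(T,\cdot)\le2\mu\qquad\text{in }U_r.
\end{equation}
Let $w(a)=|T\cap U_a|$. Apply Lemma~\ref{lem:two} to $F=W^+$ and to $F=U_r\sm W^-$, and let $b\downarrow a$. For almost every $a$ we get
\[
\mu(U_a)\le P_\Phi(W^\pm,U_a)+Cw'(a).
\]
Adding the two inequalities and using \eqref{eq:three}, we find $P_\Phi(T,U_a)\le Cw'(a)$. If $\ep$ is small, \eqref{eq:iso} gives $w^{(Q-1)/Q}\le Cw'$ almost everywhere on $(r/2,r)$. If $w(r/2)$ were positive, integration would yield $w(r)\ge cr^Q$. Thus $w(r/2)=0$ for small $\ep$.

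Put $U=U_{r/2}$ and let $F$ have finite perimeter, with $F\triangle W^+\Subset U$. For $a<b<r/2$ close to $r/2$, the last term in Lemma~\ref{lem:two} vanishes. Therefore
\[
P_\Phi(W^+,U)\le\mu(U)\le P_\Phi(F,U),
\]
and $W^+$ is a minimizer. The choice $F=W^+$ shows that $\mu=P_\Phi(W^+,\cdot)$ in $U$. Since $K=\spt\mu$, it follows that $K\cap U=\der W^+\cap U$.
\end{proof}

\section{Vertical discs}

We no longer assume that $\Phi$ is convex. Its convex envelope is the norm
\[
\Psi(\nu)=\inf\Big\{\sum_i\Phi(w_i):\ \sum_iw_i=\nu\Big\},
\]
where $1+\dim V_1$ summands suffice, by Carath\'eodory's theorem. Fix a unit vector $\nu\in V_1$ and set
\[
N=N(\nu),\quad H=\{y:\lan y,\nu\ran>0\},\quad D=\{y\in N:|y|<1\},\quad\Gamma=\overline D\sm D.
\]
Let $\cC$ consist of the loops with odd linking number with $\Gamma$. These are the loops that do not lift to the double cover of $\Omega$ obtained by gluing two copies crosswise along $D$. A relatively closed set $K$ is spanning exactly when this cover is trivial over $\Omega\sm K$. Equivalently:

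\smallskip
$(*)$ \emph{There is a union $F$ of components of $\G\sm(K\cup\overline D)$ which, near each point of $D\sm K$, occupies exactly one side of $D$.}

\begin{The}\label{the:disc}
For this boundary, $\mm=\Psi(\nu)\cH^{n-1}(D)$. If $\Psi(\nu)<\Phi(\nu)$ and $\Psi$ is not linear in any neighborhood of $\nu$, then no admissible spanning set has measure $\mm$.
\end{The}

\begin{proof}
\emph{Upper bound.} Let $\nu=w_1+\dots+w_q$. Merging parallel vectors does not increase $\sum\Phi(w_i)$, so we may take the $w_i$ nonzero and pairwise nonparallel. Fix $0<\ep\ll\sigma$ and define
\[
f(y)=\sum_i\ep\big\lfloor\lan y,w_i\ran/\ep\big\rfloor,\qquad\Sigma_t=\der\{f>t\}\cap(D+\R\nu),
\]
for $t\in\ep(\mathbb Z+\frac12)$ with $|t|<\sigma$. The sets $\Sigma_t$ lie in the slab $|\lan y,\nu\ran|\le\sigma+q\ep$, and in the union of the vertical hyperplanes $\lan y,w_i\ran\in\ep\mathbb Z$. At a point lying on just one of these hyperplanes, $f$ jumps by $\ep$, so the point belongs to at most one $\Sigma_t$. By \eqref{eq:flat} and the convergence of Riemann sums, as $\ep\to0$,
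\[
\sum_t\cM(\Sigma_t)\le(1+o(1))\,\frac{2\sigma}{\ep}\,\cH^{n-1}(D)\sum_i\Phi(w_i).
\]
There are $(1+o(1))2\sigma/\ep$ values of $t$. Choose one for which $\cM(\Sigma_t)$ is smallest, and put
\[
K=\big(\Sigma_t\cup(\Gamma+[-2\sigma,2\sigma]\nu)\big)\sm\Gamma.
\]
This set is $\G$-rectifiable. It satisfies $(*)$, with $F$ given off $K\cup\overline D$ by the set $(\{f>t\}\triangle H)\cap(D+\R\nu)$. The lateral band has measure $O(\sigma)$. Letting $\ep\to0$ and then $\sigma\to0$, we obtain $\mm\le\Psi(\nu)\cH^{n-1}(D)$.

\smallskip
\emph{Lower bound.} Let $K$ be an admissible spanning set of finite measure, and take $F$ as in $(*)$. By Lemma~\ref{lem:comp}, $F$ has finite perimeter in $\G$. By \eqref{eq:iso} on large balls, we may assume that $|F|<\infty$, after exchanging $F$ with the union of the other components.

Put $E=H\triangle F$ and $K_0=K\sm(N\sm D)$. Near each point of $D\sm K$ the function $\one_E$ is almost everywhere constant. So $|\der_HE|$ is concentrated on $K_0\cup(N\sm D)$. Lemma~\ref{lem:comp}, applied locally to $K\cup N$, gives $P_\Phi(E,K_0)\le\cM(K)$.

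Test $D_H\one_E$ against $\zeta(y)\,(1-|\lan y,\nu\ran|/s)^+$, with $\zeta\in C_c^\infty(\G)$, and let $s\to0$. Up to a vanishing error, the result is $\nu$ times the difference between the integrals of $\zeta\one_E/s$ over the two slabs of width $s$ adjacent to $N$. Hence
\[
D_H\one_E\res N=\vartheta\,\nu\,\cH^{n-1}\res N,\qquad|\vartheta|\le1.
\]
The integrable function $u=\one_E-\one_H$ therefore satisfies
\begin{equation}\label{eq:Du}
D_Hu=\nu_E|\der_HE|\res K_0-\nu\,\cH^{n-1}\res D-(1-\vartheta)\,\nu\,\cH^{n-1}\res(N\sm D).
\end{equation}
Test this against cutoffs that increase to $1$ and whose horizontal gradients tend uniformly to zero. By monotone convergence,
\begin{equation}\label{eq:bar}
\int_{K_0}\nu_E\,d|\der_HE|=(\cH^{n-1}(D)+\kappa)\,\nu\qquad\text{for some }\kappa\in[0,\infty).
\end{equation}
Choose $Y$ with $\lan Y,\cdot\ran\le\Psi$ and $\lan Y,\nu\ran=\Psi(\nu)$. Then
\[
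\cM(K)\ge\int_{K_0}\Phi(\nu_E)\,d|\der_HE|\ge\int_{K_0}\lan Y,\nu_E\ran\,d|\der_HE|\ge\Psi(\nu)\cH^{n-1}(D).
\]

\smallskip
\emph{Equality.} Suppose that $\cM(K)=\mm$. Then $\Phi(\nu_E)=\lan Y,\nu_E\ran$ almost everywhere on $K_0$. It follows that $\Psi=\lan Y,\cdot\ran$ on the closed convex cone generated by the essential range of $\nu_E$ on $K_0$. By \eqref{eq:bar} this cone contains $\nu$. By assumption, $\nu$ is not an interior point of it.

There is thus $X\in V_1\sm\{0\}$ such that $\lan X,\cdot\ran$ is nonnegative on the cone and $\lan X,\nu\ran=0$. By \eqref{eq:bar}, $\lan X,\nu_E\ran=0$ almost everywhere on $K_0$. Then \eqref{eq:Du} gives $Xu=0$. An integrable function that is invariant under the flow of $X$ vanishes, so $E=H$ almost everywhere. Consequently $K_0$ contains almost all of $D$, with $\nu_E=\nu$ there. We conclude that $\Phi(\nu)=\lan Y,\nu\ran=\Psi(\nu)$, a contradiction.
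\end{proof}

Since $\cM(D)=\Phi(\nu)\cH^{n-1}(D)$, all these discs are minimizing among admissible sets if and only if $\Phi$ is convex. The minimizing sequence built above concentrates on $\overline D$, and by $(*)$ no proper relatively closed subset of $D$ is spanning. So the conclusion of Theorem~\ref{the:main} fails for some disc whenever $\Phi$ is not convex.

\section{Homogeneous balls with nonconvex area integrand}

We follow the device of \cite{HS}, rescaling the layers until the group law is almost commutative. There is then room to perturb the profile of the ball, as is done in \cite{LN} for the Heisenberg group.

\begin{proof}[Proof of Theorem~\ref{the:fail}]
\emph{The distances.} Let $e_1,\dots,e_m$ be an orthonormal basis of $V_1$, where $m\ge2$. Write $x=x_1+\dots+x_\iota$ with $x_j\in V_j$. We define
\[
\nu_\pm=e_1\pm\tfrac12e_2,\qquad h(x_1)=1-\tfrac1{10}\min\{|\lan x_1,\nu_+\ran|,|\lan x_1,\nu_-\ran|\},
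\]
\[
B=\{x:\ |x_1|_\infty\le1,\ |x_j|\le h(x_1)\text{ for }2\le j\le\iota\}.
\]
Let $B_0\supset B$ be the convex body obtained by replacing $h$ with $1$. On the unit cube, $17/20\le h\le1$ and $h$ is $3/20$-Lipschitz for $|\cdot|_\infty$.

For $\lambda\ge1$, the linear map $T_\lambda=\lambda^{-1}\delta_\lambda$ commutes with dilations and preserves every vertical affine hyperplane. By the Baker-Campbell-Hausdorff formula,
\[
x*y:=T_\lambda^{-1}(T_\lambda x\cdot T_\lambda y)=x+y+O(|x||y|/\lambda)
\]
on bounded sets, with no error in the first layer. Let $x,y\in B$, $t\in[0,1]$ and $z=\delta_tx*\delta_{1-t}y$. Then $z_1=tx_1+(1-t)y_1$. For $j\ge2$,
\begin{align*}
|z_j|&\le t^2h(x_1)+(1-t)^2h(y_1)+Ct(1-t)/\lambda\\
&\le h(z_1)+t(1-t)\Big(\frac35-\frac{17}{10}+\frac C\lambda\Big).
\end{align*}
Thus $z\in B$ when $\lambda$ is large. Since $B$ is a compact symmetric neighborhood of the origin, $\inf\{r>0:x\in\delta_rT_\lambda B\}$ is a subadditive homogeneous norm. We obtain a homogeneous distance $d_\lambda$ with unit ball $T_\lambda B$.

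\smallskip
\emph{Their integrands.} Let $\pi$ be the orthogonal projection along $e_1$. Put $\omega=\cH^{n-1}(\pi B_0)$ and
\[
\Phi_*(\nu)=\frac{\omega|\nu|}{\max_t\cH^{n-1}(B\cap(t\nu+N(\nu)))}\,,\qquad\Phi_*(0)=0.
\]
The Jacobian of $\pi$ on $t\nu+N(\nu)$ is $|\lan\nu,e_1\ran|/|\nu|$, and each section of $B$ projects into $\pi B_0$. If its projection has measure $\omega$, then by compactness it is all of $\pi B_0$. This forces $h=1$ on an open piece of the hyperplane, which must then be $N(\nu_+)$ or $N(\nu_-)$. These two sections do project onto $\pi B_0$. Hence
\begin{equation}\label{eq:contact}
\Phi_*(\nu)\ge\lan\nu,e_1\ran,\quad\text{with equality exactly on the rays }[0,\infty)\,\nu_\pm.
\end{equation}

Let $\Phi_\lambda$ be the area integrand of $d_\lambda$, multiplied by $\omega\det T_\lambda$ in the spherical case and by $2^{Q-n}\omega\det T_\lambda$ in the Hausdorff case. These functions are comparable to $|\nu|$, uniformly for large $\lambda$. We claim that, as $\lambda\to\infty$,
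\begin{equation}\label{eq:lim}
\Phi_\lambda(\nu_\pm)\to1,\qquad\liminf\Phi_\lambda(\xi_\lambda)\ge\Phi_*(\xi)\quad\text{whenever }\xi_\lambda\to\xi.
\end{equation}
In the spherical case, left translations show that $\Phi_\lambda=\Phi_*$. This function is lower semicontinuous because $B$ is compact.

In the Hausdorff case we maximize $\cH^{n-1}(A)$ among compact sets $A\subset N(\xi_\lambda)$ with $0\in A$ and $(-A)*A\subset\delta_2B$. We may assume that $\xi\ne0$. Any Hausdorff limit $A$ of such sets satisfies $A-A\subset\delta_2B\cap N(\xi)$. The Brunn-Minkowski inequality gives
\[
\cH^{n-1}(A)\le2^{1-n}\cH^{n-1}(A-A)\le2^{Q-n}\cH^{n-1}(B\cap N(\xi)).
\]
Volume is upper semicontinuous under Hausdorff convergence, so the second part of \eqref{eq:lim} follows. For the first part, note that $B\cap N(\nu_\pm)=B_0\cap N(\nu_\pm)$ is convex and symmetric. For every $\ep\in(0,1)$, the set $\frac{1-\ep}2\,\delta_2(B_0\cap N(\nu_\pm))$ is therefore allowed when $\lambda$ is large. This proves \eqref{eq:lim}.

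\smallskip
\emph{Failure of convexity.} Let $\Psi_\lambda$ be the convex envelope of $\Phi_\lambda$. These norms are uniformly Lipschitz. Since $e_1=(\nu_++\nu_-)/2$, we have
\[
\limsup_{\lambda\to\infty}\Psi_\lambda(e_1)\le1<\Phi_*(e_1).
\]
By \eqref{eq:lim} there is an open ball $O\subset V_1$ centered at $e_1$ on which $\Psi_\lambda<\Phi_\lambda$ for all large $\lambda$. Theorem~\ref{the:disc} gives the first assertion.

\smallskip
\emph{Nonexistence.} Let $m\ge3$ and fix $\tau>0$ such that $\xi_\pm=e_1\pm\tau e_3\in O$. We claim that $\liminf\Psi_\lambda(\xi_\pm)>1$. Otherwise, take almost optimal decompositions of $\xi_\pm$ into $m+1$ vectors and pass to the limit along a subsequence. By \eqref{eq:lim}, we get
\[
\xi_\pm=\sum_iw_i,\qquad\sum_i\Phi_*(w_i)\le1=\sum_i\lan w_i,e_1\ran.
\]
By \eqref{eq:contact}, every $w_i$ is a multiple of $\nu_+$ or $\nu_-$. This contradicts $\lan\xi_\pm,e_3\ran\ne0$.

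For large $\lambda$ we thus have $\Psi_\lambda(\xi_+)+\Psi_\lambda(\xi_-)>2\Psi_\lambda(e_1)$, so $\Psi_\lambda$ is not linear on $O$. As $O$ is connected, there is $\xi\in O$ in no neighborhood of which $\Psi_\lambda$ is linear. Theorem~\ref{the:disc}, applied with $\nu=\xi/|\xi|$, completes the proof.
\end{proof}

\end{document}
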